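\documentclass{amsart}
\usepackage{amssymb}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\EE{\mathbb{E}}
\newcommand\CL{\mathrm{Cl}}
\newcommand\rk{\mathrm{rk}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Frob{\mathrm{Frob}}
\newcommand\pr{\mathrm{pr}}
\newcommand\rev{\mathrm{rev}}
\newcommand\mm{\mathfrak{m}}
\newcommand\aaa{\mathfrak{a}}
\newcommand\pp{\mathfrak{p}}
\newcommand\bp{\mathbf{p}}
\newcommand\ONE{\mathbf{1}}
\newcommand\ve{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\title[The $2^k$-ranks with a fixed number of ramified primes]{On the $2^k$-ranks of narrow class groups of quadratic fields with a fixed number of ramified primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
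Let $H$ be a finite abelian $2$-group. For every sufficiently large fixed $t$, we prove that the fields with $2\CL[2^\infty]\cong H$ have a natural density among the quadratic fields with exactly $t$ ramified primes, and that this density is the one predicted by Cohen, Lenstra, and Gerth. For each $t$, the groups we treat account for all but $O(2^{-t})$ of the family. We also obtain Stevenhagen's conjectural density for the negative Pell equation with $t$ prime factors, up to an error $O(2^{-t})$. The proof uses a presentation of a pro-$2$ Galois group in which Hilbert reciprocity becomes an identity in a free group.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{M}, Milovic gave lower bounds for the proportion of narrow class groups with an element of order $8$ among the fields $\QQ(\sqrt{dpq})$, where $d\in\{-4,\pm8\}$, and conjectured that the true proportions are those of the Cohen--Lenstra--Gerth heuristics \cite{CL,G2}. The underlying question is whether these heuristics remain valid in \emph{thin} families, where the number of ramified primes stays bounded. In this paper we prove that they hold exactly, up to a level that grows linearly with the number of primes, whenever the $4$-rank is not too large.

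Write $\CL(D)$ for the narrow class group of the quadratic field of discriminant $D$, and put $\rk_{2^k}\CL=\dim_{\FF_2}2^{k-1}\CL/2^k\CL$. Let $\mathcal D^{\nu}_t(X)$ be the set of fundamental discriminants with $|D|\le X$ and exactly $t$ distinct prime factors, negative if $\nu=0$ and positive if $\nu=1$. The $2$-rank equals $t-1$ on this set, so the object of interest is $2\CL(D)[2^\infty]$.

For each fixed $t$, Gerth \cite{G1} found the distribution of the $4$-rank. In families $\QQ(\sqrt{dp})$ with one varying prime, the $8$-rank is governed by a Frobenius class \cite{St1}, and the $16$-rank has been treated for a few values of $d$ by means of spin symbols \cite{M2,KM,Koy}. We know of no density beyond the $16$-rank in the literature on thin families. For the family of \emph{all} quadratic fields, Smith \cite{S1,S2} determined the law of $2\CL[2^\infty]$. The fields with $t$ ramified primes have density zero in that family. Moreover, his argument discards R\'edei matrices that are not generic, and for fixed $t$ these occur with positive density. With $\eta_m=\prod_{i=1}^m(1-2^{-i})$, our first result is the following.

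\begin{theorem}\label{T1}
Let $H$ be a finite abelian $2$-group of rank $r$ and exponent $2^e$, and let $t\ge\max(3r+3,\,e+2)$. Then, for $\nu\in\{0,1\}$,
\[
\lim_{X\to\infty}\frac{\#\{D\in\mathcal D_t^\nu(X):2\CL(D)[2^\infty]\cong H\}}{\#\{D\in\mathcal D_t^\nu(X):\rk_4\CL(D)=r\}}
=\frac{2^{r(r+\nu)}\eta_r\eta_{r+\nu}}{\eta_\nu\,|H|^\nu\,|\Aut H|}.
\]
For a given $t$, the discriminants for which $2\CL(D)[2^\infty]$ is not one of these groups have upper density $O(2^{-t})$.
\end{theorem}

Gerth showed that the density of the denominator tends to $2^{-r(r+\nu)}\eta_\infty/(\eta_r\eta_{r+\nu})$ as $t\to\infty$. His theorem therefore extends from the $4$-rank to the whole group: for every $H$,
\[
\lim_{t\to\infty}\lim_{X\to\infty}\frac{\#\{D\in\mathcal D_t^\nu(X):2\CL(D)[2^\infty]\cong H\}}{\#\mathcal D_t^\nu(X)}=\frac{\eta_\infty}{\eta_\nu\,|H|^\nu\,|\Aut H|}.
\]

Next, let $\mathcal P_t(X)\subset\mathcal D_t^1(X)$ consist of the discriminants without prime factors congruent to $3$ modulo $4$. Call $D$ \emph{soluble} if $\QQ(\sqrt D)$ has a unit of norm $-1$. Stevenhagen \cite[\S3]{St2} conjectured that the soluble discriminants have density
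\[
\lambda_t=\sum_{r\ge0}\frac{\alpha_{t,r}}{2^{r+1}-1}
\]
in $\mathcal P_t$, where $\alpha_{t,r}$ is the proportion of symmetric $(t-1)\times(t-1)$ matrices over $\FF_2$ of corank $r$. As $t\to\infty$ we have $\lambda_t\to0.5805\ldots$, while the lower bounds of Cremona and Odoni \cite{CO} tend to $0.4194\ldots$. Koymans and Pagano \cite{KP} proved the version of the conjecture with no restriction on the number of primes. They remark in their introduction that the version with $t$ fixed may be the harder one, and they leave it open.

\begin{theorem}\label{T2}
Let $H$ and $t$ be as in Theorem \ref{T1}. The limit formula of that theorem holds in $\mathcal P_t$ with $\nu=1$, and among the $D\in\mathcal P_t$ with $2\CL(D)[2^\infty]\cong H$ the soluble ones have density exactly $1/(2^{r+1}-1)$. The lower and upper densities of the soluble discriminants in $\mathcal P_t$ are both $\lambda_t+O(2^{-t})$.
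\end{theorem}

Both theorems are unconditional, and the implied constants are absolute. For a fixed $t$ they say nothing beyond the $2^t$-rank, or about $4$-ranks above $t/3-1$. In particular, we do not prove Stevenhagen's conjecture exactly for any single $t$, and the three families of \cite{M} lie outside our range.

We describe the class group by a $2$-adic matrix whose entries are sums of Magnus coefficients of Frobenius elements in Koch's presentation \cite{Koch}. This description follows Morishita \cite{Mor}. From Smith we take the idea of varying several primes in a grid and applying the \v{C}ebotarev theorem to one of them. Koymans and Pagano found that symmetric R\'edei matrices require a reciprocity law involving the infinite place, and the vanishing of a spin symbol; Lemmas \ref{alpha} and \ref{reversal} play those roles here.

The main new ingredient is Proposition \ref{exact}. It provides a presentation in which the product of the local relations is \emph{equal} to $1$, as in Artin's description of pure braids, while some of the Frobenius elements are lifted to the free group in any way we please. Milnor's symmetries of link invariants \cite{Mil} can then be used without assuming that invariants of lower order vanish. So we need not construct governing fields, and we need no Ramsey-type argument. This leaves room to treat the degenerate R\'edei matrices, which is what makes the densities exact.

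\section{Algebraic Criteria for the $2^k$-rank}
\subsection{Preliminaries}
Fix $t\ge3$. Let $\bp=(p_1,\dots,p_t)$ be an increasing tuple of odd primes, and let $D=p_1^*\cdots p_t^*$, where $p^*=\pm p\equiv1\bmod4$. Let $U=\{i:p_i\equiv3\bmod 4\}$, and let $u_i$ be the indicator of $i\in U$. Thus $D<0$ exactly when $|U|$ is odd. The R\'edei matrix $A\in M_t(\FF_2)$ is defined by $(-1)^{A_{ij}}=\bigl(\frac{p_j^*}{p_i}\bigr)$ for $i\ne j$ and by $A\ONE=0$, where $\ONE=(1,\dots,1)^T$. Quadratic reciprocity gives
\begin{equation}\label{QR}
A_{ij}+A_{ji}=u_iu_j\qquad(i\ne j).
\end{equation}
We call $(U,A)$ the \emph{type} of $\bp$. When tuples are ordered by $|D|$, all types satisfying \eqref{QR} have the same density (see \cite{G1,CO}).

We recall the Artin pairings (see \cite{S1,KP}). Let $\pp_i$ be the prime of $\QQ(\sqrt D)$ above $p_i$. Let $V_k$ be the space of $v\in\FF_2^t$ such that the class of $\prod\pp_i^{v_i}$ lies in $2^{k-1}\CL(D)$. Let $W_k$ be the space of $w\in\FF_2^t$ such that the genus character of $\prod(p_j^*)^{w_j}$ equals $2^{k-1}\psi$ for some $\psi:\CL(D)\to\QQ_2/\ZZ_2$. Then
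\[
\langle v,w\rangle_k=\psi\Bigl(\prod\pp_i^{v_i}\Bigr)\in\tfrac12\ZZ/\ZZ=\FF_2
\]
is a pairing on $V_k\times W_k$ with kernels $V_{k+1}$ and $W_{k+1}$, and
\[
\dim V_k=\dim W_k=1+\rk_{2^k}\CL(D).
\]
The first pairing has matrix $A$, so the type determines $V_2$, $W_2$, and the $4$-rank $r$. The vector $\ONE$ lies in every $W_k$. It lies in every $V_k$ if and only if $(\sqrt D)$ is trivial in $\CL(D)$, that is, if and only if $D<0$ or $D$ is soluble. Call a pairing on $V_k\times W_k$ \emph{admissible} if $\ONE$ lies in its right kernel and, when $D<0$, also in its left kernel. We will prove

\begin{theorem}\label{T3}
Fix a type whose $4$-rank $r$ satisfies $t\ge3r+3$, and let $2\le k\le t-1$. Among the tuples of this type with prescribed admissible pairings $\langle\,,\rangle_2,\dots,\langle\,,\rangle_{k-1}$, the pairing $\langle\,,\rangle_k$ is equidistributed in the set of admissible pairings on $V_k\times W_k$.
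\end{theorem}

\subsection{An exact form of reciprocity}
All subgroups below are closed. If $F$ is a free pro-$2$ group with finite basis $(x_s)$, we identify $\ZZ_2[[F]]$ with $\ZZ_2\langle\!\langle X_s\rangle\!\rangle$ by $x_s=1+X_s$. We write $g[\omega]$ for the coefficient in $g$ of the monomial given by a word $\omega$, and $\mm=(2,X_s)$ for the maximal ideal. Let $\kappa$ be the cyclotomic character on $\mu=\mu_{2^\infty}$.

For a place $\ell$ of $\QQ$, the maximal pro-$2$ quotient $G_\ell$ of the absolute Galois group of $\QQ_\ell$ has a minimal presentation $F_\ell/N_\ell$ with one relation $\rho_\ell$ (see \cite[Chapter 10]{Koch}). For an odd prime $p$ we have $\rho_p=y_px_py_p^{-1}x_p^{-p}$, where $x_p$ generates inertia and $y_p$ is a Frobenius element. At infinity, $\rho_\infty=\gamma^2$. At $2$ we take generators $x_\alpha,x_\beta,y_\beta$ dual to the Kummer characters of $-1,2,5$, with $x_\alpha,x_\beta$ in the inertia group. The unramified quotient is $\ZZ_2$, so the word $\rho_2$ becomes trivial when $x_\alpha=x_\beta=1$. Its quadratic part modulo $2$ is given by the Hilbert symbol. Hence, with $Y=y_\beta-1$,
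\begin{equation}\label{dyadic}
\rho_2\equiv1+X_\alpha^2+X_\beta Y+YX_\beta+2\cdot(\text{a linear form in }X_\alpha,X_\beta)\bmod\mm^3 .
\end{equation}

For finite $\ell$, the transgression $\Hom_{F_\ell}(N_\ell,\mu)\to H^2(G_\ell,\mu)=\QQ_2/\ZZ_2$ is surjective. Its source embeds in $\mu$ by evaluation at $\rho_\ell$, and it is injective on elements of order $2$ because the presentation is minimal. So it is an isomorphism, of the form $f\mapsto\iota_\ell(f(\rho_\ell))$ with $\iota_\ell:\mu\cong\QQ_2/\ZZ_2$. By inflation--restriction, every crossed homomorphism $F_\ell\to\mu$ then vanishes on $N_\ell$. In other words, $\kappa$ kills the Fox derivatives of $\rho_\ell$. Replacing $x_p$ by $x_p^u$, with $u\in\ZZ_2^\times$, raises $f(\rho_p)$ to the power $u$. We normalize $x_p$ once and for all so that $\iota_p=\iota_2$. At infinity $f(\gamma^2)=\pm1$, and the invariant of the transgression is again $\iota_2(f(\gamma^2))$.

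Let $S$ be a finite set of odd primes, and let $G_S$ be the Galois group of the maximal pro-$2$ extension of $\QQ$ unramified outside $S\cup\{2,\infty\}$. Choose a decomposition group at each of these places. The images of $x_\alpha,x_\beta$ and the $x_p$ are dual to the Kummer characters of $-1,2$ and the $p^*$, so they generate $G_S$ minimally. A \emph{framing} of $S$ consists of such a choice, a presentation $G_S=F/N$ with $F$ free, and lifts to $F$ of all the local generators, such that $x_\alpha,x_\beta$ and the $x_p$ form a basis of $F$. The map $H^2(G_S,\FF_2)\to\bigoplus_\ell H^2(G_\ell,\FF_2)$ is injective, so $N$ is the normal closure of the $\rho_\ell$ for $\ell\in S\cup\{2,\infty\}$ \cite[Chapter 11]{Koch}. Put
\[
\Pi=\Bigl(\prod_{p\in S}\rho_p\Bigr)\rho_2\rho_\infty\in N,
\]
with the primes in increasing order. We call the framing \emph{exact} if $\Pi=1$.

For a normal subgroup $M$ of $F$ contained in $N$, let $M^\sharp$ be the subgroup generated by the elements $gzg^{-1}z^{-\kappa(g)}$ with $g\in F$ and $z\in M$. Then $M/M^\sharp$ is abelian, and $F$ acts on it through $\kappa$.

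\begin{lemma}\label{approx}
If $\Pi\in M^\sharp$, then the framing becomes exact after the elements $y_p$, $y_\beta$, and $\gamma$ are multiplied by suitable elements of $M$.
\end{lemma}
\begin{proof}
Let $M_1=M$ and $M_{j+1}=M_j^2[M_j,F]$. These groups have trivial intersection. So it suffices to show that if $\Pi\in M_j^\sharp$, then corrections from $M_j$ move $\Pi$ into $M_{j+1}^\sharp$.

Let $\aaa$ be the kernel of $\kappa:\ZZ_2[[F]]\to\ZZ_2$. In the variables $x_s-\kappa(x_s)$ one sees that $\aaa\mm=\aaa\cap(2,\mm^2)$, and that $\aaa/\aaa\mm\cong\mm/(2,\mm^2)$ is the Frattini quotient of $F$. In particular $N-1\subset\aaa\mm$. In $\overline M=M_j/M_{j+1}^\sharp$, the image of $M_{j+1}$ is centralized by $N$. Together with any one element of $\overline M$, this image therefore generates an abelian $F$-stable subgroup, and $\aaa\mm$ kills that subgroup. Hence $N$ centralizes $\overline M$. Thus $\overline M$ is a $\ZZ_2[[F]]$-module killed by $\aaa\mm$, and the image of $M_j^\sharp$ is $\aaa\overline M$.

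Multiplying $y_p,y_\beta,\gamma$ on the left by elements $z_\ell\in M_j$ adds $\sum_\ell\partial_\ell z_\ell$ to the class of $\Pi$ in $\overline M$. Here $\partial_\ell$ is the Fox derivative of $\rho_\ell$ with respect to the generator being changed. All $\partial_\ell$ lie in $\aaa$. Modulo $(2,\mm^2)$ they are $x_p-1$, $x_\beta-1$, and $\gamma-1$, by \eqref{dyadic}. Since $\gamma$ moves $\sqrt{-1}$, they form a basis of $\aaa/\aaa\mm$. So $\sum_\ell\partial_\ell\overline M=\aaa\overline M$, as required.
\end{proof}

\begin{prop}\label{exact}
Let $S=S'\sqcup P$, and fix a framing $G_{S'}=F'/N'$ of $S'$. For each $q\in P$, let $g_q\in F'$ be any element whose image in $G_{S'}$ is a Frobenius element at $q$. Then $S$ has an exact framing such that the map $F\to F'$ which kills the $x_q$ for $q\in P$, and preserves the other basis elements, sends each $y_q$ to $g_q$.
\end{prop}
\begin{proof}
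Choose decomposition groups in $G_S$ that lie over the given ones, and such that $y_q$ and $g_q$ have the same image in $G_{S'}$. Take any lifts. Each $f\in\Hom_F(N,\mu)$ transgresses to a Brauer class of $\QQ$. Its invariant is $\iota_2(f(\rho_\ell))$ at $\ell\in S\cup\{2,\infty\}$ and zero elsewhere. The invariants sum to zero, so $f(\Pi)=1$. By duality $\Pi\in N^\sharp$, and Lemma \ref{approx} makes the framing exact.

Let $K$ be the kernel of $F\to F'$. As $N$ maps onto $N'$, we can multiply each $y_q$ on the left by an element of $N$ so that it maps to $g_q$. Now $\Pi$ lies in $M=[K,N]$. This group is normally generated by the commutators $[h,\rho_\ell]$ with $h\in K$. Since $\kappa(K)=1$, each map $h\mapsto[h,\rho_\ell]$ is a homomorphism $K\to M/M^\sharp$. So every element of $M/M^\sharp$ has the form $\prod_\ell[h_\ell,\rho_\ell]$. Conjugating the local generators at $\ell$ by a suitable $h_\ell\in K$ therefore gives a framing with $\Pi\in M^\sharp$, and we apply Lemma \ref{approx} again. Neither step changes any image in $F'$.
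\end{proof}

\subsection{A $2$-adic R\'edei matrix}
Take an exact framing of a set $S$ containing $p_1,\dots,p_t$. Kill the $x_p$ with $p\nmid D$, and write $i$ for the index $p_i$. We obtain elements $y_1,\dots,y_t,y_\beta,\gamma$ of the free pro-$2$ group on $x_1,\dots,x_t,x_\alpha,x_\beta$ that satisfy
\begin{equation}\label{star}
\prod_{i=1}^t\bigl(y_ix_iy_i^{-1}x_i^{-p_i}\bigr)\cdot\rho_2(x_\alpha,x_\beta,y_\beta)\cdot\gamma^2=1.
\end{equation}
For a fixed framing, the coefficient $y_s[\omega]$ depends only on those $p_i$ for which $i$ occurs in $s\omega$. Likewise, $\gamma[\omega]$ depends only on those $p_i$ for which $i$ occurs in $\omega$. Let $e_i\in\{0,1\}$ be the parity of $\sum_{j=1}^ty_i[j]$, and define $R=R(\bp)\in M_t(\ZZ_2)$ by
\begin{equation}\label{defR}
R_{ij}=\sum_\omega(-2)^{|\omega|}\,y_i[\omega j]-e_i\delta_{ij},
\end{equation}
where $\omega$ runs over all words in $1,\dots,t$, including the empty word.

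\begin{prop}\label{matrix}
We have $R\equiv A\bmod2$ and $R\ONE=0$. If $D<0$, then $\ONE^TR=0$. The spaces $V_k$ and $W_k$ consist of the reductions of the vectors $\tilde v,\tilde w\in\ZZ_2^t$ with $\tilde v^TR\equiv0$ and $R\tilde w\equiv0\bmod2^{k-1}$, respectively, and
\begin{equation}\label{pairing}
\langle v,w\rangle_k=2^{1-k}\,\tilde v^TR\tilde w\bmod2 .
\end{equation}
\end{prop}
\begin{proof}
For $z\in(\QQ_2/\ZZ_2)^t$, let $x_i$ act on $\QQ_2/\ZZ_2$ by $m\mapsto z_i-m$, and let the other basis elements of $F$ act trivially. Expanding in the $X_i$ shows that $y_ix_i^{e_i}$ acts as translation by $(Rz)_i$. So $\rho_{p_i}$ acts as translation by $2(Rz)_i$. For constant $z$ the image of $F$ has order $2$, which gives $R\ONE=0$. If $D<0$, then $\gamma$ acts as a reflection, and \eqref{star} gives $\ONE^TR=0$. The congruence $R\equiv A$ holds because $x_j$ is dual to $p_j^*$.

By \eqref{star}, the action factors through $G_S$ if and only if $2Rz=0$. In that case its restriction to $\QQ(\sqrt D)$ is a character $\psi_z$ of $\CL(D)$, and $\psi_z(\pp_i)=(Rz)_i$. Every character of $2$-power order arises in this way, since the narrow Hilbert class field is generalized dihedral over $\QQ$. We have $\psi_z=0$ exactly when $z$ is constant, and $\psi_{w/2}$ is the genus character attached to $w$. Taking $z=\tilde w/2^k$ gives the description of $W_k$ and of the pairing. The description of the left kernels $V_k$ follows by induction from the Smith normal form of $R$.
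\end{proof}

\section{Strategy for the Proof of the Main Theorems}
\subsection{From Theorem \ref{T3} to Theorems \ref{T1} and \ref{T2}}
The even discriminants have density zero in our families, so we ignore them. Fix a type with $t\ge3r+3$, and put $r_k=\rk_{2^k}\CL(D)$. By Theorem \ref{T3}, the ranks $r_2=r,r_3,\dots,r_t$ form a Markov chain in which $r_{k+1}$ is the nullity of a uniformly random $(r_k+\nu)\times r_k$ matrix over $\FF_2$.

The ranks $\rk_{2^{k-1}}$ of the cokernel of a Haar-random map $\ZZ_2^{r+\nu}\to\ZZ_2^r$, conditioned to vanish modulo $2$, follow the same chain. Without the conditioning, counting sublattices as in \cite{FW} shows that the cokernel is a given group $H$ of rank $r$ with probability
\[
\frac{\eta_r|H|^r}{|\Aut H|}\cdot|H|^{-r-\nu}\cdot\frac{\eta_{r+\nu}}{\eta_\nu}.
\]
Dividing by $2^{-r(r+\nu)}$ gives the formula of Theorem \ref{T1} within each type, because $r_2,\dots,r_t$ identify $H$ when $t\ge e+2$.

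If $U=\emptyset$ and $r_t=0$, then $D$ is soluble exactly when the line $V_t\subset V_2$ contains $\ONE$. By Theorem \ref{T3}, the law of this line, given the ranks, is invariant under $\mathrm{GL}(V_2)$. Since $\ONE\in V_2$, the probability of solubility is $1/(2^{r+1}-1)$.

It remains to bound the density of what was left out. The conditional mean of $2^{r_{k+1}}-1$ is $(2^{r_k}-1)2^{-r_k-\nu}$, which is at most $\min(1,\frac12(2^{r_k}-1))$. So $r_t>0$ has probability at most $2^{3-t}$. Next, fix $U$ and delete the last row and column of $A$. The result is a fixed matrix plus a uniformly random symmetric matrix of size $n=t-1$. Its corank is at least $r$, with equality when $U=\emptyset$. It kills a given $m$-dimensional subspace with probability at most $2^{-mn+m(m-1)/2}$, and there are at most $4\cdot2^{m(n-m)}$ such subspaces. Hence $r\ge m$ has density at most $4\cdot2^{-m(m+1)/2}$, and the types with $3r+3>t$ have density $O(2^{-t})$. Theorems \ref{T1} and \ref{T2} follow.

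\subsection{Reduction to exponential sums}
From now on, fix a type $(U,A)$ and an integer $k$ as in Theorem \ref{T3}. The word ``bounded'' means bounded in terms of $t$. Write $c\cdot R=\sum c_{ij}R_{ij}$. Call a matrix \emph{trivial} if it has the form $f\ONE^T$ or, when $D<0$, the form $f\ONE^T+\ONE g^T$. Over $\ZZ/2^k$, the trivial matrices form the annihilator of the module $\mathcal M$ of matrices satisfying $R\ONE=0$ and, when $D<0$, also $\ONE^TR=0$.

A non-trivial character of the group of admissible pairings on $V_k\times W_k$ is given by a non-trivial matrix $c\in V_k\otimes W_k\subset V_2\otimes W_2$. By a \emph{lift} of $c$ we mean a matrix $\tilde c$ over $\ZZ/2^k$ which is a sum of $r$ matrices of the form $zw^T$, and whose reduction modulo $2$ differs from $c$ by a trivial matrix. Put
\[
\Phi_{\tilde c}(R)=\begin{cases}\exp(2\pi i\,\tilde c\cdot R/2^k)&\text{if }R\equiv A\bmod 2,\\0&\text{otherwise.}\end{cases}
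\]
Formula \eqref{pairing} defines $k$ pairings for every $R\in\mathcal M$. Let $\Phi(R)$ be the value of the character $c$ at the $k$-th pairing if $R\equiv A$ and the earlier pairings are the prescribed ones. Let $\Phi(R)=0$ otherwise. We must show that $\Phi(R(\bp))$, which does not depend on the framing, has mean zero.

\begin{lemma}\label{fourier}
The function $\Phi$ is a linear combination of the $\Phi_{\tilde c}$, where $\tilde c$ runs over the lifts of $c$.
\end{lemma}
\begin{proof}
Choose $t-1-r$ independent rows of $A$. For $R\equiv A$, the same rows of $R$ define a surjection whose kernel is free, with a basis $\ONE,w_1,\dots,w_r$. Every $\tilde w$ with $R\tilde w\equiv0\bmod2^j$ is congruent modulo $2^j$ to an element of this kernel. Split $\Phi$ according to the kernel. On the set $R\equiv A$, each piece is a function of $Rw_1,\dots,Rw_r$. It is therefore a combination of the $\Phi_{\tilde c}$ with $\tilde c=\sum z_iw_i^T$. Finally, $\Phi(R+2^{k-1}R')=(-1)^{c\cdot R'}\Phi(R)$ for $R'\in\mathcal M$. Averaging over $R'$ removes every $\tilde c$ that is not a lift of $c$.
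\end{proof}

Fix $0<\delta<1$, and cut the range above $\exp((\log\log X)^2)$ into intervals whose endpoints have ratio $1+\delta$. A \emph{box} is a product $P_1\times\dots\times P_t$ on which $|D|\le X$, where $P_i$ is the set of primes in one such interval in the class modulo $4$ prescribed by $U$, and the $t$ intervals are distinct and increasing. By the classical estimates of Landau and Hardy--Ramanujan for integers with $t$ prime factors, the boxes cover all but a proportion $O_t(\delta)+o(1)$ of the tuples with $|D|\le X$ and the given $U$. So it suffices to show that $\Phi$ has mean $o(1)$ on each box, uniformly as $X\to\infty$. By a framing of a box we mean a framing of $\bigcup P_i$.

\subsection{Switches}
Fix an exact framing of a box, and a set $I\subset\{1,\dots,t\}$ with $|I|\ge2$. Call two tuples in the box \emph{$I$-close} if the following quantities agree modulo $2^{2t}$:
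\begin{itemize}
\item the primes $p_1,\dots,p_t$;
\item the coefficients $y_s[\omega]$ with $|\omega|\le2t$ such that $s\omega$ omits some letter of $I$;
\item the coefficients $\gamma[\omega]$ with $|\omega|\le2t$ such that $\omega$ omits some letter of $I$.
\end{itemize}
Here $s$ may be $\beta$, and $\omega$ may involve $\alpha$ and $\beta$. For $a\in I$, let $F^{(a)}$ be the free pro-$2$ group on $x_\alpha,x_\beta$ and the $x_i$ with $i\ne a$. Let $\bar y_a\in F^{(a)}$ be the image of $y_a$ under $x_a\mapsto1$.

Let $2\le n\le k$. Let $\zeta\in F^{(a)}$ satisfy $\zeta-1\in\mm^n\setminus\mm^{n+1}$, and suppose that $\zeta$ becomes trivial whenever one of the $x_s$ with $s\in I\setminus\{a\}$ is killed. We call $(I,n,\zeta)$ a \emph{switch for $\tilde c$ at $a$} if the following holds for every box and every exact framing. Whenever $\bp$ has type $(U,A)$, the tuple $\bp'$ is $I$-close to $\bp$, and
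\begin{equation}\label{twist}
\bar y_a(\bp')\equiv\bar y_a(\bp)\,\zeta^{\ve}\bmod\mm^{n+1}\qquad\text{with }\ve\in\{0,1\},
\end{equation}
the tuple $\bp'$ also has type $(U,A)$, and
\begin{equation}\label{flip}
\tilde c\cdot R(\bp')\equiv\tilde c\cdot R(\bp)+2^{k-1}\ve\bmod2^k .
\end{equation}

\begin{prop}\label{PA}
For each non-trivial $c\in V_2\otimes W_2$ there is an index $a$ such that every lift of $c$ has a switch at $a$.
\end{prop}

\begin{prop}\label{PB}
For each index $a$, every box has an exact framing for which $\Phi_{\tilde c}(R(\bp))$ has mean $o(1)$ on the box, for all $\tilde c$ that have a switch at $a$. The estimate is uniform in the box as $X\to\infty$.
\end{prop}

Together with Lemma \ref{fourier}, these two propositions imply Theorem \ref{T3}.

\section{Preliminaries on Magnus Coefficients}
Throughout this section, $\bp$ has type $(U,A)$, the tuple $\bp'$ is $I$-close to it, and \eqref{twist} holds. We write $\Delta$ for the value of a quantity at $\bp'$ minus its value at $\bp$. The graded ring of the $\mm$-adic filtration is $\FF_2[\pi]\langle X_s\rangle$, where $\pi$ is the class of $2$. Let $Z$ be the leading term of $\zeta-1$, which has degree $n$. The action of $\gamma$ on square roots shows that
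\[
\gamma\equiv1+X_\alpha+\sum_{i\in U}X_i\bmod\mm^2 .
\]

\subsection{Words in which $a$ occurs once}
Consider the equation
\begin{equation}\label{linear}
[X_a,Z]+\sum_{s}[X_s,Y_s]+\Bigl[X_\alpha+\sum_{i\in U\setminus\{a\}}X_i,\;C\Bigr]+\pi C=0,
\end{equation}
where $s$ runs over $\{1,\dots,t,\beta\}\setminus\{a\}$. The unknowns $Y_s$ and $C$ are homogeneous of degree $n$, and each of their monomials contains $X_a$ exactly once.

\begin{lemma}\label{compare}
Suppose that $(Y_s,C)$ solves \eqref{linear}. Modulo monomials containing $X_a$ at least twice, the differences $\Delta y_s$ for $s\ne a$, and $\Delta\gamma$, lie in $\mm^n$. Their classes in degree $n$ are $\ve Y_s$ and $\ve C$.
\end{lemma}
\begin{proof}
We first show that \eqref{linear} with $Z=0$ has only the zero solution, in any degree. Otherwise, divide a solution by the largest possible power of $\pi$ and set $\pi=0$. Put $T_\alpha=C$, $T_\beta=Y_\beta$, and $T_i=Y_i+u_iC$ for $i\neq a$. The equation becomes
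\[
T:=\sum_{s\ne a}X_sT_s=\sum_{s\ne a}T_sX_s .
\]
So $T[s\omega]=T[\omega s]$ for all $s\ne a$, while no word of $T$ begins with $a$. Rotating each word until $a$ comes first gives $T=0$, a contradiction.

Now work modulo $\mm^{n+2}$ and modulo monomials containing $X_a$ at least twice. By closeness, the factors $x_i^{-p_i}$ agree at the two tuples, and every monomial of $\Delta y_s$ ($s\ne a$) and of $\Delta\gamma$ contains $X_a$. The $a$-th factor of \eqref{star} involves $y_a$ only through $\bar y_a$, so it changes by $\ve[X_a,Z]$.

Suppose that $\Delta y_s$ and $\Delta\gamma$ lie in $\mm^m$ for some $m\le n$, with classes $Y_s'$ and $C'$ in degree $m$. In degree $m+1$, the factor containing $y_s$ changes by $[X_s,Y_s']$; for $s=\beta$ this follows from \eqref{dyadic}. The factor $\gamma^2$ changes by the last two terms of \eqref{linear}, with $C'$ in place of $C$. By \eqref{star}, these changes sum to zero. By the uniqueness just proved, $(Y_s',C')$ vanishes if $m<n$ and equals $\ve(Y_s,C)$ if $m=n$.
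\end{proof}

Assume from now on that \eqref{linear} has a solution; we will exhibit one for each $\zeta$ that we use. As $n\ge2$, the parities of all $y_i[j]$ are unchanged. So $\bp'$ has type $(U,A)$, and $\Delta e_i=0$. Write $R=R^{(1)}+R^{(2)}$, where $R^{(2)}$ collects the terms of \eqref{defR} for which $i\omega j$ contains $a$ at least twice. Put $Y_a=Z$. Let $Y_{ij}\in\FF_2$ be the sum of the coefficients of those monomials of $Y_i$ that end in $X_j$ and involve neither $X_\alpha$ nor $X_\beta$, with any power of $\pi$ allowed. Then
\begin{equation}\label{DR}
\Delta R^{(1)}_{ij}\equiv2^{n-1}\ve\,Y_{ij}\bmod2^n,\qquad\Delta R^{(2)}\equiv0\bmod2^{|I|-1}.
\end{equation}
The first congruence follows from Lemma \ref{compare} and \eqref{twist}. The second holds because a word $i\omega j$ that contains all of $I$, and $a$ twice, has $|\omega|\ge|I|-1$.

\subsection{Two kinds of commutators}
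A \emph{Lie monomial} is an iterated bracket of the $X_s$. When $Z$ is a Lie monomial, we take $\zeta$ to be the group commutator of the same shape. Modulo $2$, Lie polynomials are invariant under the reversal $\omega\mapsto\omega^{\rev}$ of words. For distinct letters, put
\[
L(s_1,\dots,s_m)=[\cdots[[X_{s_1},X_{s_2}],X_{s_3}],\dots,X_{s_m}].
\]
If $m\ge2$, then by induction exactly one word of $L$ begins with $s_1$, exactly one begins with $s_2$, and an even number begin with each other letter. The same holds for last letters.

Let $\sigma$ be the linear map that sends a word to the sum of its cyclic rotations, and write $\sigma(X_aZ)=\sum_sX_sT_s$. Then $T_a=Z$. Invariance under rotation gives
\begin{equation}\label{cyclic}
\sum_s[X_s,T_s]=0 .
\end{equation}

Given a matrix $c$, assign to the edge $\{i,j\}$ of the complete graph on $\{1,\dots,t\}$ the weight $c_{ij}+c_{ji}\bmod2$. The weight of a cycle is the sum of the weights of its edges, and we call the cycle \emph{odd} or \emph{even} accordingly.

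\begin{lemma}\label{generic}
Let $c$ be an integer matrix and let $|I|=n+1$. If $n=2$, write $I=\{a,s_1,s_2\}$, take $Z=L(s_1,s_2)$, and let $\tau$ be the weight of the triangle $I$. If $n\ge3$, write $I=\{a,a',s_1,\dots,s_{n-1}\}$, take $Z=[X_{a'},L(s_1,\dots,s_{n-1})]$, and let $\tau$ be the weight of the quadrilateral $(a,s_1,a',s_2)$. Then $Y_s=T_s$, $C=0$ solves \eqref{linear}, and
\[
c\cdot\Delta R\equiv2^{n-1}\ve\tau\bmod2^n .
\]
\end{lemma}
\begin{proof}
The first claim is \eqref{cyclic}. By \eqref{DR}, it remains to compute $\sum c_{ij}Y_{ij}$. Each word of $X_aZ$, read cyclically, contributes the sum of the $c_{ij}$ over the pairs in which $i$ immediately follows $j$. For $n=2$ this gives $\tau$. For $n\ge3$, let $\omega$ be a word of $L$ with first letter $f$ and last letter $l$. The words $aa'\omega$ and $a\omega a'$ together contribute
\[
c_{aa'}+c_{a'a}+c_{fa}+c_{fa'}+c_{al}+c_{a'l}.
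\]
Summing over $\omega$ gives $\tau$.
\end{proof}

For symmetric $c$ all weights vanish. In that case we use commutators that involve $x_\alpha$.

\begin{lemma}\label{alpha}
Let $C$ be a non-zero Lie monomial of degree $n$ in the letters of $I$, in which $a$ and at least one other letter occur exactly once. There is a Lie monomial $Z\neq0$, with the letters of $C$ except that $\alpha$ replaces $a$, for which \eqref{linear} has a solution with the following properties.
\begin{enumerate}
\item For $i\notin U$, every monomial of $Y_i$ involves $X_\alpha$ or $\pi$.
\item If $c\in M_t(\FF_2)$ is symmetric and its rows indexed by $U$ vanish, then
\[
\sum_{i,j}c_{ij}Y_{ij}=\sum c_{ij}\,C[i\omega j],
\]
where the last sum contains one word $i\omega j$ from each pair of mutually reverse words.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\sigma(fg)=\sigma(gf)$ and $\sigma(f[g,h])=\sigma([f,g]h)$. Repeated use of these rules gives $\sigma(X_\alpha C)=\sigma(X_aZ)$ with $Z$ as stated, and then $T_\alpha=C$. By the Jacobi identity, $C=\sum_{i\ne a}[X_i,E_i]$, where $E_i$ is a Lie polynomial in the letters of $C$ with one $i$ removed. Put $E_a=0$. By \eqref{cyclic}, a solution of \eqref{linear} is given by $C$, by $Y_\beta=0$, and by
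\[
Y_i=T_i+u_iC+\pi E_i\qquad(i\ne a).
\]
Every word of $T_i$ and of $Z$ contains $\alpha$. This proves (1), and it shows that $Y_{ij}=\sum_\omega E_i[\omega j]$ for $i\notin U$. No arrangement of the letters of $C$ is a palindrome. So (2) follows from
\[
C[i\omega j]=E_i[\omega j]+E_j[i\omega]=E_i[\omega j]+E_j[\omega^{\rev}i].\qedhere
\]
\end{proof}

\subsection{Words in which $a$ is repeated}
Lemma \ref{compare} does not control $R^{(2)}$, whose terms are analogues of spin symbols of $p_a$. The next two lemmas show that these terms cancel where we need them to.

\begin{lemma}\label{reversal}
Let $m=|I|\le n$, and let $c$ be a symmetric matrix with entries $0$ and $1$. If $m=n$, assume that the rows of $c$ indexed by $U$ vanish. If $m=2$, assume that $c_{aa}=0$. Then $c\cdot\Delta R^{(2)}\equiv0\bmod2^m$.
\end{lemma}
\begin{proof}
We must show that $\sum c_{ij}\Delta y_i[\omega j]$ is even, where $i\omega j$ runs over the words that consist of the letters of $I$, with $a$ taken twice.

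Work modulo $2$. Call a coefficient $y_s[\omega']$ or $\gamma[\omega']$ \emph{short} if $|\omega'|<m$. A short coefficient either omits a letter of $I$ or involves $a$ exactly once. So it is unchanged, by closeness, Lemma \ref{compare}, or \eqref{twist}. Write $\sim$ for congruence up to a polynomial in short coefficients that is the same polynomial for $\bp$ and $\bp'$.

For $|\omega'|=m$ we have $y_s^{-1}[\omega']\sim y_s[\omega']$, by the geometric series. We also have $y_s^{-1}[\omega']\sim y_s[\omega'^{\,\rev}]$, by the anti-automorphism $X_i\mapsto(1+X_i)^{-1}-1$. The $s$-th factor of \eqref{star} is $(1+y_sX_sy_s^{-1})x_s^{-p_s}$. Setting $x_\alpha=x_\beta=1$ and taking the coefficient of $i\omega j$ in \eqref{star}, we get
\[
y_i[\omega j]+y_j[\omega^{\rev}i]+u_i\gamma[\omega j]+u_j\gamma[i\omega]\sim0 .
\]
If $m<n$, the two coefficients of $\gamma$ are unchanged, for the same reason as the short ones. If $m=n$ and $c_{ij}\ne0$, then $u_i=u_j=0$. In both cases the terms of our sum that belong to a word and to its reverse cancel. A palindrome can occur only if $m=2$ and $i=j=a$, and then $c_{ij}=0$.
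\end{proof}

Call an index $b$ \emph{isolated} if $b\notin U$ and the $b$-th column of $A$ vanishes. By \eqref{QR}, the $b$-th row then vanishes too. For such $b$, let $\Lambda$ be the \emph{commutative} power series ring over $\FF_2$ in the $X_i$ with $1\le i\le t$ and $i\ne b$. Put $\psi(g)=\sum_\omega g[\omega b]X^\omega\in\Lambda$, where $\omega$ runs over the words in these letters. Let $\varphi_{b,m}$ be the part of $\psi(y_b)$ of degree $m$, and let $\nabla=\sum_iX_i^2\,\partial/\partial X_i$.

\begin{lemma}\label{diagonal}
Let $b$ be isolated, let $|I|\ge3$, and let $2\le m<k$. Suppose that
\[
y_b[\omega b],\ \gamma[\omega b]\quad(|\omega|\le m-1)\qquad\text{and}\qquad y_i[\omega b]\quad(i\ne b,\ |\omega|\le m-2)
\]
are unchanged modulo $2$, for words $\omega$ as above. Then $\nabla\Delta\varphi_{b,m}=0$ if $m\ge3$, while for $m=2$ we have
\[
\nabla\Delta\varphi_{b,2}=\sum_{i,j\ne b}\Delta y_i[jb]\,X_iX_j^2 .
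\]
\end{lemma}
\begin{proof}
Let a bar denote the involution $1+X_i\mapsto(1+X_i)^{-1}$ of $\Lambda$. On a homogeneous element it acts as $1+\nabla$, up to terms of higher degree. Represent the free group by $3\times3$ matrices over $\Lambda$ as follows. Send $x_\alpha$ and $x_\beta$ to $1$. For $i\ne b$, send $x_i$ to $\mathrm{diag}(1,1+X_i,1)$. Send $x_b$ to the unipotent Jordan block. Then
\[
g\longmapsto\begin{pmatrix}1&\chi(g)\overline{\psi(g)}&*\\0&\chi(g)&\psi(g)\\0&0&1\end{pmatrix},\qquad\chi(g)=\prod_{i\ne b}(1+X_i)^{g[i]},
\]
since this shape holds on the generators and is preserved by products. Put $\psi_i=\psi(y_i)$, $\psi_\infty=\psi(\gamma)$, and $\xi=\chi(y_b)$. As $b$ is isolated, the series $\psi_\infty$ and $\psi_i$ for $i\ne b$ have no constant term, and $\xi+1$ has order at least $2$. Since $|I|\ge3$, closeness shows that $\xi$ and $\chi(\gamma)$ are unchanged in the degrees that matter.

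Up to factors that are values of $\chi$ in the first column below, the factors of \eqref{star} have the following entries. For $i=b$ we use that the Jordan block has order $4$ and that $p_b\equiv1\bmod4$.
\[
\begin{array}{c|ccc}
&(1,2)&(2,3)&(1,3)\\\hline
i\ne b&X_i\bar\psi_i&X_i\psi_i&X_i\psi_i\bar\psi_i\\
i=b&\bar\xi+1&\xi+1&\bar\xi\psi_b+\xi\bar\psi_b+\bar\xi+1\\
\gamma^2&(1+\chi(\gamma))\bar\psi_\infty&(1+\chi(\gamma))\psi_\infty&\chi(\gamma)\psi_\infty\bar\psi_\infty
\end{array}
\]
The $(1,3)$ entry of the product vanishes. It is the sum of the last column and of cross terms, each being the product of a $(1,2)$ entry, a $(2,3)$ entry, and a value of $\chi$. We take its part of degree $m+1$.

All entries in the first two columns have order at least $2$. So the cross terms involve $\psi_i$ ($i\ne b$) and $\psi_\infty$ only up to degree $m-2$, and they are unchanged. In $\psi_\infty\bar\psi_\infty$, the product of the parts of degrees $1$ and $m$ occurs twice and cancels. In $\psi_i\bar\psi_i$, the product of the parts of degrees $1$ and $m-1$ cancels in the same way if $m\ge3$. If $m=2$, it occurs once and equals $\sum_jy_i[jb]X_j^2$. Finally, in $\bar\xi\psi_b+\xi\bar\psi_b$ the two copies of $\varphi_{b,m+1}$ cancel, and $\varphi_{b,m}$ contributes $\nabla\varphi_{b,m}$. Every remaining term is unchanged by hypothesis.
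\end{proof}

\section{Proof of Proposition \ref{PA}}
We begin with three remarks on the weights attached to a matrix $c$ over $\FF_2$.

\begin{enumerate}
\item[(a)] If all triangles are even, then the weight of $\{i,j\}$ is $f_i+f_j$ for some vector $f$. So $c+f\ONE^T$ is symmetric.
\item[(b)] If triangles of both parities occur, then every vertex $a$ lies on an odd quadrilateral. Indeed, the weight of $(a,s_1,a',s_2)$ is the sum of the weights of $\{a,s_1,s_2\}$ and $\{a',s_1,s_2\}$. If this always vanishes, then each triangle avoiding $a$ has the parity of the three triangles that join its edges to $a$, and so all triangles have the same parity.
\item[(c)] Let $\Sigma$ be a set of at least $2r+3$ indices. If the bilinear form $c$ has rank at most $r$ on the space of vectors supported on $\Sigma$ with coordinate sum zero, then some triangle in $\Sigma$ is even. Otherwise the weights on $\Sigma$ would be $1+f_i+f_j$. Then $c+c^T$ would be the dot product on that space, which has rank at least $|\Sigma|-2>2r$.
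\end{enumerate}

Let $c\in V_2\otimes W_2$ be non-trivial, and let $\tilde c$ be a lift. In each case below, $\zeta$ involves every letter of $I\setminus\{a\}$, so only \eqref{flip} has to be checked. Whenever $n=k\le|I|$, we have $\Delta R\equiv0\bmod2^{k-1}$ by \eqref{DR}. We may then replace $\tilde c$ in \eqref{flip} by $c$, with entries $0$ and $1$.

\subsection{The case of an odd triangle}
Suppose that some triangle is odd for $c$. If $k=2$, apply Lemma \ref{generic} to this triangle. Let $k\ge3$. Since $W_2/\langle\ONE\rangle$ has dimension $r$, remark (c) gives an even triangle, and then (b) gives an odd quadrilateral. Extend it to a set $I$ of size $k+1\le t$, and apply Lemma \ref{generic} with $n=k$.

\subsection{The symmetric case}
Now suppose that all triangles are even. By (a), we may add a trivial matrix $f\ONE^T$ to make $c$ symmetric. Its rows, and hence its columns, lie in $W_2$. The difference $v$ of two columns still lies in $V_2$, so $(A+A^T)v=0$. By \eqref{QR}, this means that $v_i=\sum_{j\in U}v_j$ for all $i\in U$. Thus $v$ is constant on $U$, and it vanishes there if $D>0$.

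If $U\ne\emptyset$, choose $l\in U$ and replace $c_{ij}$ by $c_{ij}+c_{il}+c_{lj}+c_{ll}$. This changes $c$ by a trivial matrix, since for $D>0$ the $l$-th row and column are constant. We may therefore assume that $c$ is symmetric and non-trivial, that its rows lie in $W_2$, and that its rows indexed by $U$ vanish. If $U=\emptyset$, we remain free to add $\ONE\ONE^T$.

First let $k=2$, and take $n=2$. If the diagonal is not constant, choose $I=\{a,s\}$ with $c_{aa}=0$ and $c_{ss}=1$, and take $\zeta=x_s^2$. Then $Z=\pi X_s+X_s^2$. Equation \eqref{linear} is solved by $Y_s=\pi X_a+[X_s,X_a]$, with all other unknowns zero. The only non-zero $Y_{ij}$ is $Y_{ss}$, so \eqref{DR} and Lemma \ref{reversal} give \eqref{flip}. If the diagonal is constant, we may assume that it is zero. Choose $I=\{a,s\}$ with $c_{as}=1$, and apply Lemmas \ref{alpha} and \ref{reversal} with $C=[X_a,X_s]$.

Next let $k\ge3$, and suppose that the off-diagonal entries of $c$ are not all equal. Then there are distinct $a,s_1,s_2$ with $c_{as_1}\ne c_{as_2}$. Take $n=k$, $I=\{a,s_1,\dots,s_{k-1}\}$, and $C=[X_a,L(s_1,\dots,s_{k-1})]$. The words of $X_aL$ represent the pairs of mutually reverse words of $C$. So the sum in Lemma \ref{alpha}(2) is $c_{as_1}+c_{as_2}=1$. Again \eqref{DR} and Lemma \ref{reversal} give \eqref{flip}.

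\subsection{The diagonal case}
In the remaining case $k\ge3$, and we may assume that $c$ is diagonal. Let $B=\{b:c_{bb}=1\}$, which is non-empty. The rows of $c$ lie in $W_2$, so every $b\in B$ is isolated. Also $|B|\le r$, because $\ONE\in W_2$ and $\dim W_2=r+1<t$. Up to a trivial matrix we have $\tilde c=c+2c_1$, and so
\begin{equation}\label{split}
\tilde c\cdot R=\sum_{b\in B}R_{bb}+2\,c_1\cdot R .
\end{equation}
Let $\Sigma$ be the complement of $B$, so that $|\Sigma|\ge2r+3$. On vectors supported on $\Sigma$ with sum zero, the form $2c_1$ agrees with $\tilde c$, which is a sum of $r$ matrices $zw^T$. Hence $c_1\bmod2$ has rank at most $r$ there. From now on, weights refer to $c_1$. By (c), some triangle in $\Sigma$ is even.

Suppose that $k=3$, and choose $a\in B$. The weights of the three triangles that join $a$ to the edges of an even triangle sum to zero. So there is an even triangle $I=\{a,s_1,s_2\}$ with $s_1,s_2\in\Sigma$. Take $n=2$ and $Z=L(s_1,s_2)$. By Lemma \ref{generic}, the last term of \eqref{split} is unchanged modulo $8$. By closeness, so is $R_{bb}$ for $b\in B\setminus\{a\}$. Modulo $8$, the change $\Delta R_{aa}$ is $4$ times the coefficient of $X_{s_1}X_{s_2}$ in $\Delta\varphi_{a,2}$. Lemma \ref{diagonal} applies with $m=2$, since the coefficients in its hypothesis involve at most two letters. It shows that this coefficient equals $\Delta y_{s_2}[s_1a]$, which is $\ve$ modulo $2$ by Lemmas \ref{compare} and \ref{generic}. This proves \eqref{flip}.

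Finally let $k\ge4$, and choose $a\notin B$. For a set $J$, write $X^J=\prod_{j\in J}X_j$. There are two possibilities, depending on the lift.

\emph{Some triangle is odd.} By (b), the vertex $a$ lies on an odd quadrilateral. Apply Lemma \ref{generic} to $c_1$, with $|I|=k$ and $n=k-1$. The last term of \eqref{split} then changes by $2^{k-1}\ve$. For $b\in B\setminus I$, closeness gives $\Delta R_{bb}\equiv0\bmod2^k$. For $b\in B\cap I$, it shows that $\Delta R_{bb}$ is $2^{k-1}$ times the coefficient of $X^{I\setminus\{b\}}$ in $\Delta\varphi_{b,k-1}$. Lemma \ref{diagonal} applies with $m=k-1$, since the coefficients in its hypothesis involve at most $k-1$ letters. Hence $\nabla\Delta\varphi_{b,k-1}=0$. Taking the coefficient of $X_lX^{I\setminus\{b\}}$, for any $l\in I\setminus\{b\}$, gives $\Delta R_{bb}\equiv0\bmod 2^k$. This proves \eqref{flip}.

\emph{All triangles are even.} By (a), we may assume that $c_1$ is symmetric modulo $2$. Choose $b_0\in B$ and a set $I=\{b_0,s_1,\dots,s_{k-3},a\}$ of size $k-1$. Apply Lemma \ref{alpha} with $n=k$ and
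\[
C=[X_{b_0},L(b_0,s_1,\dots,s_{k-3},a)].
\]
By \eqref{DR} and Lemma \ref{reversal}, we have $c_1\cdot\Delta R\equiv0\bmod2^{k-1}$. So the last term of \eqref{split} is unchanged modulo $2^k$. Exactly one pair of mutually reverse words of $C$ has equal first and last letters, and this letter is $b_0$. Lemma \ref{alpha}(2) therefore gives
\[
\sum_{b\in B}\Delta R^{(1)}_{bb}\equiv2^{k-1}\ve\bmod2^k .
\]

It remains to show that $\Delta R^{(2)}_{bb}\equiv0\bmod2^k$ for $b\in B$. If $b\notin I$, this follows from closeness. If $b\in I$, then $\Delta R_{bb}^{(2)}$ is $2^{k-1}$ times the coefficient of $X_aX^{I\setminus\{b\}}$ in $\Delta\varphi_{b,k-1}$. Each coefficient in the hypothesis of Lemma \ref{diagonal}, for $m=k-1$, either omits a letter of $I$, or involves $a$ exactly once and belongs to a word of length less than $n$. So these coefficients are unchanged, and $\nabla\Delta\varphi_{b,k-1}=0$.

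Choose $l\in I\setminus\{a,b\}$ and take the coefficient of $X_aX_lX^{I\setminus\{b\}}$ in this equation. We find that $X_aX^{I\setminus\{b\}}$ and $X_lX^{I\setminus\{b\}}$ have the same coefficient in $\Delta\varphi_{b,k-1}$. The second coefficient is a sum of terms $\Delta y_b[\omega b]$, where $\omega b$ has length $n$, contains $a$ once, and does not contain $\alpha$. These terms are even by Lemmas \ref{compare} and \ref{alpha}(1). This proves \eqref{flip}.

In every case the index $a$ was chosen independently of the lift, so Proposition \ref{PA} is proved.

\section{Proof of Proposition \ref{PB}}
We use the following theorem of Lemke Oliver and Smith \cite[Definition 1.8 and Theorem 1.9]{LOS}. Fix $d\ge2$ and $0<\epsilon<1$, and put $c_0=\min(\sqrt\epsilon/18,\,1/(29\sqrt d))$. Call a Galois number field $M\ne\QQ$, of degree at most $d$ and absolute discriminant $d_M$, \emph{bad} if some faithful irreducible character $\chi$ of its Galois group satisfies
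\[
\Bigl|\sum_{q\le T}\chi(\Frob_q)\Bigr|\ge\frac{T}{\log T}\exp\bigl(-c_0\sqrt{\log T}\bigr)\quad\text{for some }T\ge(\log d_M)^{2+d/(2\epsilon)}.
\]
Here $q$ runs over the unramified primes. Then the number of bad fields with $d_M\le y$ is $O_{d,\epsilon}(y^{2\epsilon})$.

\subsection{A random framing}
Let $S'=\bigcup_{i\ne a}P_i$, and fix a framing $G_{S'}=F'/N'$. Independently for each $q\in P_a$, choose a Haar-random conjugate of $\Frob_q$ in $G_{S'}$, and then a Haar-random lift $g_q\in F'$ of it. Proposition \ref{exact} gives an exact framing of the box for which
\[
\bar y_a(\bp)=\pr_{\bp}(g_{p_a}).
\]
Here $\pr_{\bp}:F'\to F^{(a)}$ kills the generators of the odd primes that do not occur in $\bp$. This map does not depend on $p_a$. We will show that some outcome of the random choice has the required property.

Fix a switch $(I,n,\zeta)$ for each $\tilde c$ that has one at $a$. Let $\Gamma$ be the finite image of $F^{(a)}$ modulo $\mm^{n+1}$. In this group $\zeta$ is central of order $2$. The box splits into a bounded number of $I$-closeness classes $\mathcal K$. By the definition of a switch, on each class we can write
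\[
\Phi_{\tilde c}(R(\bp))=\Psi(\pr_{\bp}(g_{p_a})),
\]
where $\Psi:\Gamma\to\mu_{2^k}\cup\{0\}$ satisfies $\Psi(g\zeta)=-\Psi(g)$. (Set $\Psi=0$ on the cosets of $\langle\zeta\rangle$ that are not attained.) There are boundedly many such functions $\Psi$.

Each quantity in the definition of closeness is independent of some $p_s$ with $s\in I$. So the indicator of $\mathcal K$ is a product $\prod_{s\in I}h_s$, where $h_s$ takes values in $\{0,1\}$ and does not depend on $p_s$. Apply the Cauchy--Schwarz inequality once for each $s\in I$. Writing $\EE$ for averages, we obtain
\begin{equation}\label{box}
\Bigl|\EE_{\bp}\,1_{\mathcal K}(\bp)\,\Psi(\pr_{\bp}(g_{p_a}))\Bigr|^{2^{|I|}}\le\EE_Q\bigl|\EE_{q\in P_a}\Theta_Q(g_q)\bigr|^2 .
\end{equation}
Here the cube $Q$ consists of an ordered pair of primes from each $P_s$ with $s\in I\setminus\{a\}$, and of one prime from each $P_s$ with $s\notin I$. The function $\Theta_Q(g)$ is the product of $\Psi(\pr_{\bp}(g))$ over the vertices $\bp$ of $Q$, with complex conjugation at alternate vertices. The right side of \eqref{box} depends on the framing only through the $g_q$. It therefore suffices to show, for each $\Psi$, that its expectation over the random choice is $o(1)$.

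\subsection{Application of the \v{C}ebotarev theorem}
We may assume that each pair in $Q$ consists of distinct primes, since the other cubes have proportion $o(1)$. Let $\zeta_0\in F'$ be the word $\zeta$ written in the generators belonging to one vertex of $Q$. The projection attached to any other vertex kills $\zeta_0$. Hence
\[
\Theta_Q(g\zeta_0)=-\Theta_Q(g).
\]
Moreover, $\Theta_Q$ factors through a quotient of $F'$ of bounded order, in which $x_p$ is trivial for every $p\in S'$ not occurring in $Q$. So the expectation of $\Theta_Q(g_q)$ is $\theta_Q(\Frob_q)$, where $\theta_Q$ is a class function on $\Gal(M_Q/\QQ)$ with $|\theta_Q|\le1$. Here $M_Q$ is a Galois field of bounded degree $d$ which contains $\sqrt{-1}$ and is unramified at the odd primes outside $Q$. As $\zeta_0$ lies in the Frattini subgroup, $\theta_Q$ has mean zero on both cosets of $\Gal(M_Q/\QQ(\sqrt{-1}))$. By independence, the expectation of $|\EE_q\Theta_Q(g_q)|^2$ is at most
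\begin{equation}\label{last}
\bigl|\EE_{q\in P_a}\theta_Q(\Frob_q)\bigr|^2+|P_a|^{-1}.
\end{equation}

The product of $\theta_Q$ with the indicator of a class modulo $4$ is a bounded combination of non-trivial irreducible characters. Each of these is faithful on the Galois group of a subfield $M$ of $M_Q$. Only finitely many such $M$ are unramified at all odd primes, and the classical \v{C}ebotarev theorem handles them. If the largest ramified prime $p$ of $M$ is odd, then $d_M\le p^{c_1}$ for a bounded constant $c_1\ge1$. Take $\epsilon=1/(4c_1)$ in the theorem of Lemke Oliver and Smith. For each $s$, it follows that only $O((\max P_s)^{1/2})=o(|P_s|)$ primes $p\in P_s$ arise in this way from a bad field. We discard the cubes that contain such a prime.

Every prime of $P_a$ exceeds $\exp((\log\log X)^2)$, and hence exceeds any fixed power of $\log d_M$ when $X$ is large. So \eqref{last} is $o(1)$ for all the remaining cubes, uniformly. This proves Proposition \ref{PB}, and with it Theorems \ref{T1}, \ref{T2}, and \ref{T3}.

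\end{document}
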